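# The pinned Falconer conjecture up to an error $O(1/d)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$. We prove that every compact set $E\subset\mathbb R^d$ of Hausdorff dimension greater than $\frac d2+\frac3{d+12}$ contains a point $x$ for which $\{|x-y|:y\in E\}$ has positive Lebesgue measure. The conjectured threshold is $d/2$. The best previous threshold was $\frac d2+\frac14-\frac1{8d+4}$.

## 1. Introduction

Write $\Delta_x(E)=\{|x-y|:y\in E\}$. Falconer [F] showed that sets of dimension below $d/2$ can have null distance sets. His conjecture states that $\bigcup_{x\in E}\Delta_x(E)$ has positive length whenever $\dim_HE>d/2$. It was recently proved by OpenAI [O]; see [CFLQX] for a quantitative planar account, and also [ILLLR, BIY].

The stronger *pinned* conjecture asks for a single $x\in E$ with $|\Delta_x(E)|>0$. It is open in every dimension. The following thresholds were known to suffice:

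- $\frac{d+1}2$, by Peres and Schlag [PS];
- $\frac d2+\frac14+\frac1{8d-4}$, by Du and Zhang [DZ] with Liu's identity [L];
- $\frac54$ for $d=2$, by Guth, Iosevich, Ou and Wang [GIOW], and $\frac d2+\frac14$ for even $d$ [DIOWZ];
- $\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$, by Du, Ou, Ren and Zhang [DORZ].

In high dimensions all of these miss the conjecture by about $1/4$ or more. We obtain an error that tends to zero.

**Theorem 1.** *Let $d\ge3$ and $s=\frac d2+\frac3{d+12}$. If $E\subset\mathbb R^d$ is compact and $\dim_HE>s$, then $|\Delta_x(E)|>0$ for some $x\in E$. In fact, $\dim_H\{x\in E:|\Delta_x(E)|=0\}\le s$.*

This improves [DORZ] for every $d\ge3$:

| $d$ | 3 | 4 | 10 | 100 |
|---|---|---|---|---|
| [DORZ] | 1.714 | 2.222 | 5.238 | 50.249 |
| Theorem 1 | 1.700 | 2.188 | 5.136 | 50.027 |

We do not reach $d/2$ itself, and we do not improve the planar threshold.

**Idea of the proof.** By duality, we need an $L^2$ bound for a superposition of spherical waves of frequency $R$ centred at the pins. Two such waves interact only near the line through their centres. So passing from one scale to the next costs the number of clusters of pins that are aligned with a typical point of $E$.

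The main new ingredient, Proposition 5, bounds this number by the $j$-th root of the excess branching of the pins, with $j$ comparable to $d$. A total excess of about $R^{1/2}$ already makes a Schur test lossless. The total loss is therefore $R^{O(1/d)}$. Proposition 5 requires directions that do not concentrate near a hyperplane, which we arrange by working in adapted boxes.

**Inputs and credit.** The only deep input is Ren's radial projection theorem [R], which builds on [OSW] and is also used in [DORZ]. We use neither decoupling nor the theorem of [O]. Mass profiles and scale-dependent cutoffs come from [KS, O, CFLQX]. The multiscale $L^2$ orthogonality is related to the ball inflation of Gan, Liu and Wu [GLW]. Thin flats are studied in [BOZ], and related projection estimates in [CSWZ]. The path counting in Section 3 is in the spirit of Christ's method of refinements, and the selection of convex sets in Section 6 in that of Wang and Zahl.

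**Notation.** Put
$$\varepsilon=\frac3{d+12}\le\frac15,\qquad s=\frac d2+\varepsilon,\qquad k_d=\lfloor d/2\rfloor+1,$$
so that $k_d-1<s<k_d\le d-1$. We write $V^r$ for the $r$-neighbourhood of $V$. An *$r$-tube through $x$* is the $r$-neighbourhood of a line through $x$. For a set $G$ of pairs, $G_x=\{y:(x,y)\in G\}$. A measure $\lambda$ is *$(t,J)$-Frostman* if its total mass $|\lambda|$ is at most $1$ and $\lambda(B(x,r))\le Jr^t$ for all $x,r$.

## 2. Thin tubes and thin flats

Throughout, $J\ge2$. In the next three statements, $1\le k\le u-1$ and $k-1<t'<t\le k$, and constants depend only on these parameters.

**Theorem R** (Ren [R, Theorem 1.13]). *There is $N$ with the following property. Let $\lambda_1,\lambda_2$ be $(t,O(1))$-Frostman measures on the unit ball of $\mathbb R^u$ with supports at distance $\sim1$. Let $r_0\le1$ and $J\ge N$. Let $A$ be the set of pairs lying in a common $V^{r_0}$, where $V$ is a $k$-plane with $(\lambda_1+\lambda_2)(V^{r_0})\ge1/J$. Then there is a set $B$ with $(\lambda_1\times\lambda_2)(B)\lesssim J^{-1/N}$ such that*
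$$\lambda_2\big(T\setminus(A_x\cup B_x)\big)\lesssim (J/r_0)^Nr^{t'}$$
*for every $x\in\operatorname{supp}\lambda_1$ and every $r$-tube $T$ through $x$.*

We first show that a typical point lies in essentially one heavy plate.

**Lemma 2.** *There is $N$ with the following property. Let $\lambda$ be $(t,J)$-Frostman on the unit ball and let $r\le1$. Then there are $k$-planes $V_x\ni x$, Borel in $x$, such that the following holds for all $x$ outside a set of measure at most $1/J$. If $V$ is a $k$-plane with $x\in V^{rJ^{-N}}$ and $\lambda(V^{rJ^{-N}})\ge1/J$, then $V^{rJ^{-N}}\cap B(0,1)\subset V_x^r$.*

*Proof.* Use the standard metric on $k$-planes meeting $B(0,2)$. If $V,W$ are at distance at least $b$, then $V^a\cap W^a\cap B(0,1)$ lies within $O(a/b)$ of a $(k-1)$-plane. Its measure is therefore $\lesssim J(a/b)^{t-k+1}$.

Put $r_i=rJ^{-iN/3}$, and call $V$ *heavy* if $\lambda(V^{r_3})\ge1/J$. Let $\mathcal V$ be a maximal $r_2$-separated family of heavy planes. For large $N$, the sets $V^{r_3}$, $V\in\mathcal V$, have pairwise intersections of measure at most $J^{-10}$. Inclusion–exclusion gives $\#\mathcal V\le3J$.

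Discard the sets $V^{Cr_2}\cap W^{Cr_2}$ for $V,W\in\mathcal V$ at distance at least $r_1$. Their total measure is at most $9J^2J^{-10}\le1/J$. For a remaining $x$, all heavy planes $V$ with $x\in V^{r_3}$ lie within $O(r_1)$ of one member of $\mathcal V$. Let $V_x$ be its translate through $x$, or the translate of a fixed plane if there is no such $V$. ∎

**Proposition 3.** *There is $N$ with the following property. For every $(t,J)$-Frostman $\lambda$ on the unit ball there are $k$-planes $V_x\ni x$ and a Borel set $B$ with $\lambda^2(B)\le1/J$ such that*
$$\lambda\big(T\setminus(V_x^{1/J}\cup B_x)\big)\le J^Nr^{t'}$$
*for every $x$ and every $r$-tube $T$ through $x$.*

*Proof.* Cover the pairs at distance at least $1/J$ by $J^{O(1)}$ Whitney products $Q\times Q'$. Rescale each to unit size and apply Theorem R to $J^{-1}\lambda|_Q$ and $J^{-1}\lambda|_{Q'}$. Use $J_1=J^{N_1}$ in place of $J$, and $r_0=J_1^{-N_2}$.

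For large $N_1$, the exceptional sets have total $\lambda^2$-measure at most $1/(2J)$. For large $N_2$, Lemma 2, applied with $J_1$ and $r=1/J$, puts all the sets $A_x$ inside one $V_x^{1/J}$, unless $x$ lies in a set of measure $1/J_1$. Add to $B$ the pairs with such $x$, and those with $x\notin\operatorname{supp}\lambda$. Finally, $B(x,1/J)\subset V_x^{1/J}$. Summing over the Whitney products proves the claim. ∎

We now iterate this. Points of the projective space $\mathbb P^u$ are represented by unit vectors in $\mathbb R^{u+1}$.

**Proposition 4.** *Let $1\le j\le u$, $t=u+1-j$ and $t-1<t'<t$. There is $N$ with the following property. Let $\Theta$ be an absolutely continuous $(t,J)$-Frostman measure on $\mathbb P^u$. Suppose that the $1/J$-neighbourhood of every hyperplane has mass at most $\beta$, where $\beta\ge1/J$. Then there is a set $\mathcal G$ of $j$-tuples with $\Theta^j(\mathcal G^c)\le N\beta$, on which $|v_1\wedge\dots\wedge v_j|\ge J^{-N}$, such that*
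$$\int_{\mathcal G}\operatorname{dist}\big(z,\operatorname{span}(v_1,\dots,v_j)\big)^{-t'}\,d\Theta^j\le J^N|z|^{-t'}\qquad(z\in\mathbb R^{u+1}).\tag{1}$$

*Proof.* Choose $t=t_0>t_1>\dots>t_{j-1}>t'$. Given $v_1,\dots,v_i$, let $\pi_i$ be the projection onto the projective space of $\{v_1,\dots,v_i\}^\perp$, and let $\Theta_i$ be the image of $\Theta$. Each $\Theta_i$ satisfies the same hyperplane bound as $\Theta$. Call a point $v$ *thin* for $\Theta_i$ if $\Theta_i(B(v,r))\le J^{N_i}r^{t_i}$ for all $r$. The restriction $\lambda_i$ of $\Theta_i$ to its thin points is $(t_i,J^{O(1)})$-Frostman.

Let $b_i$ be the measure of the set of $(v_1,\dots,v_{i+1})$ for which $\pi_iv_{i+1}$ is not thin. We claim that $b_i\lesssim\beta$ for suitable $N_i$. With $N_0=1$ we have $b_0=0$.

Fix $i\le j-2$ and $v_1,\dots,v_i$. Apply Proposition 3 to $\lambda_i$ with $k=t\le u-i-1$ and a large power of $J$. Do this in finitely many affine charts, chosen so that any two points lie in a common chart. The exceptional plates have mass at most $\beta$. We obtain sets $G_v$ with $\int\lambda_i(G_v^c)\,d\lambda_i(v)\lesssim\beta$ such that the projection $\sigma_v$ of $\lambda_i|_{G_v}$ from $v$ is $(t_{i+1},J^{O(1)})$-Frostman.

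Take $v=\pi_iv_{i+1}$. By the Besicovitch maximal inequality, $\Theta_{i+1}(B(w,r))\le J\sigma_v(B(w,r))$ for all $r$, outside a set of $w$ of $\sigma_v$-measure $O(1/J)$. Hence $b_{i+1}\le2b_i+O(\beta)$ if $N_{i+1}$ is large. This proves the claim.

Let $\mathcal G$ consist of the tuples in which, for every $i<j$, the point $\pi_iv_{i+1}$ is thin and $v_{i+1}$ is at distance at least $1/J$ from the span of its predecessors. Then $\Theta^j(\mathcal G^c)\lesssim\beta$, and the wedge bound holds. Moreover,
$$\operatorname{dist}(z,\operatorname{span}(v_1,\dots,v_{i+1}))=\operatorname{dist}(z,\operatorname{span}(v_1,\dots,v_i))\,\sin\angle(\pi_iz,\pi_iv_{i+1}).$$
Integrate in $v_j,\dots,v_1$, in that order. Since $t'<t_i$, the Frostman bound for $\lambda_i$ makes each integration cost $J^{O(1)}$. This gives (1). ∎

## 3. The incidence estimate

For $\theta\in\mathbb R^u$ and $z\in\mathbb R^{u+1}$, put $\pi_\theta z=(z_1,\dots,z_u)-z_{u+1}\theta$.

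**Proposition 5.** *Let $1\le j\le u$, $t=u+1-j$, $q\ge2$ and $C_0\ge1$. There is $N$ with the following property. Let $\delta\le1/J\le\beta\le1$ and $D\ge1$. Let $\Theta$ be a measure of mass at most $1$ on $B(0,C_0)\subset\mathbb R^u$ with*
$$\Theta(B(\theta,r))\le Jr^t\quad(r\ge\delta),\qquad \Theta(V^{1/J})\le\beta\quad\text{for all hyperplanes }V.$$
*Let $\mathcal P\subset[0,1]^{u+1}$ be $\delta$-separated, with $\#(\mathcal P\cap B(z,r))\le A(r/\delta)^t$ for $r\ge\delta$. Put $H=J^ND^{u+1}\delta^{-1/q}A^{1/j}$. Then*
$$\sum_{z\in\mathcal P}\Theta\Big\{\theta:\#\{z'\in\mathcal P:|\pi_\theta(z-z')|\le D\delta\}>H\Big\}\le N\beta^{1/j}\,\#\mathcal P.\tag{2}$$

*Proof.* Divide $\mathbb R^u$ into $\delta$-cubes and spread the mass of $\Theta$ uniformly in each. Viewed on $\mathbb P^u$ through $\theta\mapsto(\theta,1)$, the new measure satisfies the hypotheses of Proposition 4 with $CJ$ and $C\beta$. Let $\mathcal G$ be the resulting set, for $t'=t-1/q$.

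For $\theta$ in a cube with centre $\bar\theta$, partition $\mathbb R^{u+1}$ into *tubes*: the preimages under $\pi_{\bar\theta}$ of a grid of side $CD\delta$. Call a tube *rich* if it contains at least $H'=3^{-u}H$ points of $\mathcal P$. Let $\mathcal F$ be the set of pairs $(z,\theta)$ whose tube is rich, and put $|\mathcal F|=\sum_z\Theta(\mathcal F_z)$. The tube of a pair counted in (2) is rich or adjacent to a rich tube. So the left side of (2) is at most $3^u|\mathcal F|$.

Suppose that $|\mathcal F|\ge b\,\#\mathcal P$, where $b=C_1\beta^{1/j}$ and $C_1$ is large. Perform the following deletions for as long as possible:

- delete all remaining pairs at a point $z$ if their directions have measure less than $b/4$;
- delete all remaining pairs of a tube if it retains fewer than $H'/4$ points.

Each kind of deletion removes at most $|\mathcal F|/4$ in total. So a nonempty set $\mathcal F'$ survives.

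Start a random walk at a surviving point $z_0$. Given $z_{i-1}$, choose $\theta_i$ according to $\Theta$ conditioned on $\mathcal F'_{z_{i-1}}$. Then choose $z_i$ uniformly among the surviving points of the corresponding tube. The law of $(\theta_1,\dots,\theta_j)$ is at most $(4/b)^j\Theta^j$. For large $C_1$, this tuple therefore lies in $\mathcal G$ with probability at least $1/2$.

Each step has the form $z_i-z_{i-1}=c_i(\theta_i,1)+O(D\delta)$. Given a tuple in $\mathcal G$ and the endpoint $z_j=z$, the wedge bound determines every $c_i$ to within $J^{O(1)}D\delta$. So there are at most $J^{O(1)}D^{(u+1)(j-1)}$ possible paths. There are none unless $z-z_0$ lies within $O(D\delta)$ of the span of the vectors $(\theta_i,1)$. By (1),
$$\frac12\le\Big(\frac{16}{bH'}\Big)^jJ^{O(1)}D^{(u+1)j}\sum_{z\in\mathcal P}\Big(\frac{\delta}{\delta+|z-z_0|}\Big)^{t-1/q}\le H^{-j}J^{O(1)}D^{(u+1)j}\delta^{-1/q}A,$$
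where we used $b\ge1/J$. This is false when $N$ is large. ∎

## 4. A lemma on sequences

The next lemma decides which estimate to use at each scale. Let $q$ be a large integer, and put
$$M=q^2,\qquad T_n=1-\frac nM,\qquad n^*=n+\Big\lfloor\frac{M-n}3\Big\rfloor,\qquad c=\frac4{d+5}.$$

**Lemma 6.** *Let $h_0\ge\dots\ge h_M$ satisfy $h_n\le sT_n$, and put $S_n=h_n-\frac{d-1}2T_n$. Call $n$ **dense** if*
$$h_n-h_v\ge\frac{s(v-n)-3d}M\qquad\text{for all }n\le v\le n^*.$$
*Let $\mathcal Z$ be a union of $d+1$ intervals of length at most $10q$. Suppose that numbers $L_n$ satisfy $L_M\le C/M$ and, for $n<M$:*

- **(A)** $L_n\le L_{n+1}+1/M+C/M^2$;
- **(B)** $L_n\le\max(L_{n+1},\,S_n+C/M)+C/M^2$;
- **(C)** $L_n\le L_{n+1}+C/M^2$ *if $n$ is not dense;*
- **(D)** $L_n\le L_{n'}+c(S_n-S_{n'})+C/M$ *if $n\notin\mathcal Z$ is dense and $n<n'\le\min(n+q,n^*)$.*

*Then $L_0\le2\varepsilon+O(q^{-1}\log q)$, with a constant depending only on $d$ and $C$.*

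*Proof.* Put
$$e=\tfrac12+\varepsilon,\qquad\gamma=\frac{2\varepsilon}s,\qquad B=\frac1c+\frac{2s}3-e,\qquad P_*=\frac{e-2\varepsilon}{1/c-1}=\frac{2(d+6)}{(d+1)(d+12)}.$$
We need three inequalities:
$$e\le 2s/3,\qquad ce\le2\varepsilon,\qquad P_*\le\gamma\,(s/3+BP_*).\tag{3}$$
The first two are immediate. The third is equivalent to $\gamma B\ge5/(d+6)$. Since $B=\frac34(d+1)-\frac s3$ and $2s\le d+\frac25$, we have $\gamma B\ge\frac1{d+12}\big(7+\frac{27}{5d+2}\big)$. So it suffices that $10d^2-59d+126\ge0$, which always holds.

Let $D_n=L_n-\gamma h_n^+$. We show that for every $n$ there is $b\ge n^*$ with
$$D_n\le\max(0,D_b)+O(1/q).\tag{4}$$
After $O(\log q)$ applications of (4) we reach a level $b\ge M-2$, where $L_b\le O(1/M)$. Since $\gamma h_0^+\le2\varepsilon$, this proves the lemma.

The level $M$ is dense. By (C) and the monotonicity of $h$, we may advance $n$ to the next dense level. So assume that $n$ is dense, and put
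$$P=\frac{(S_n-\gamma h_n^+)^+}{1/c-1}.$$
From $h_n\le sT_n$ we get $P\le P_*T_n$ and $S_n\le(e/s)h_n$. The latter and (3) give $P\le\gamma h_n^+$.

Set $p_1=n$. Let $p_i'$ be the last dense level in $[p_i,\min(p_i+q,p_i^*)]$, and let $p_{i+1}$ be the next dense level. Put
$$\varpi_i=\min\Big\{\frac{p_i'-p_i}M,\ c\,(S_{p_i}-S_{p_i'})^+\Big\}.$$
Stop at the first $i$ for which either

(a) $\Pi:=\varpi_1+\dots+\varpi_i\ge P$, or

(b) there is no dense level in $(p_i',(p_i')^*]$.

Write $p=p_i'$ and $b=p^*$. There are $O(q)$ stages, and $\Pi\le P+1/q$. From now on we suppress errors $O(1/q)$.

Use (A) or (D) on each $[p_l,p_l']$. The intervals starting in $\mathcal Z$ have total length $O(q)$, and on them we use (A). Between consecutive intervals, use (A) once and then (C). This gives
$$L_n\le L_p+\Pi.\tag{5}$$

Let $a_v=sT_v-h_v=eT_v-S_v$. Density of $v$ means that $a\ge a_v-3d/M$ on $[v,v^*]$. So $a$ is essentially nondecreasing along $p_1,p_1',p_2,\dots,p$. Across $[p_l,p_l']$ it increases by at least $\varpi_l/c-e(p_l'-p_l)/M-O(1/M)$. Put $\sigma=\sum_l(p_l'-p_l)/M$, so that $\Pi\le\sigma\le T_n-T_p$. Then
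$$a_v\ge a_n+\Pi/c-e\sigma\qquad(p\le v\le b).$$
Since $T_b\le\frac23(T_n-\sigma)$ and $e\le2s/3$, it follows that
$$S_v\le S_n-\Pi/c\quad(p\le v\le b),\qquad h_b\le h_n-sT_n/3-B\Pi.$$
By (3) and $\Pi\le P_*T_n$, we have $\Pi\le\gamma(sT_n/3+B\Pi)$. Together with $\Pi\le\gamma h_n^+$, this yields
$$\Pi+\gamma h_b^+\le\gamma h_n^+.\tag{6}$$

In case (b), (A) and (C) give $L_p\le L_b$. In case (a), (B) gives $L_p\le\max(L_b,S_n-\Pi/c)$, and $\Pi+S_n-\Pi/c\le\gamma h_n^+$ because $\Pi\ge P$. In both cases (5) and (6) give (4). ∎

## 5. The $L^2$ estimate in a box

Keep $q$ and $M=q^2$. Put $\zeta=M^{-2}$ and $R=K^M$, where $K$ is a power of $2$, large in terms of all other constants. Constants in $O(\cdot)$ depend only on $d$. Constants in $\lesssim$ may also depend on $q$ and on fixed Frostman constants, but not on $R$.

Let $(w_x)$ be a Borel family of functions on $\mathbb R$ with $\|w_x\|_2\lesssim1$ and with $\widehat{w_x}$ supported in $\{2^{-M}R\le|r|\le2R\}$. Put
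$$F_x(y)=w_x(|x-y|^2),\qquad\omega_i(x,y)=\frac{y_i-x_i}{y_d-x_d}\quad(1\le i<d).$$
Write $\omega_U=(\omega_i)_{i\in U}$. We have the identity
$$\omega_i(x',y)-\omega_i(x,y)=\frac{(x_i-x_i')-\omega_i(x,y)(x_d-x_d')}{y_d-x_d'}.\tag{7}$$

**Lemma 7.** *Let $x,x'$ and $\operatorname{supp}a$ lie in a fixed bounded set, with $y_d-x_d\sim y_d-x_d'\sim1$ on $\operatorname{supp}a$. Let $R^{-1/2}\le\tau\le1$ and $|x_d-x_d'|\lesssim(R\tau^2)^{-1}$. Suppose that $|\partial^\alpha a|\lesssim_\alpha\tau^{-|\alpha|}$ for derivatives in the variables $(y_U,y_d)$, and that*
$$|\omega_U(x,y)-\omega_U(x',y)|\gtrsim R^\zeta(R\tau)^{-1}\qquad\text{on }\operatorname{supp}a.$$
*Then $\big|\int F_x\overline{F_{x'}}\,a\,dy\big|\lesssim R^{-100d}$.*

*Proof.* Expand $w_x$ and $w_{x'}$ by Fourier inversion; their transforms have $L^1$ norm $\lesssim R^{1/2}$. The phase is $\Phi=r|y-x|^2-r'|y-x'|^2$. In the variables $(y_U,y_d)$,
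$$\nabla\Phi=2r(y_d-x_d)(\omega_U(x,y),1)-2r'(y_d-x'_d)(\omega_U(x',y),1).$$
Hence $|\nabla\Phi|\gtrsim R^\zeta/\tau$. The Hessian is $2(r-r')I$, and $|r-r'|\lesssim|\partial_d\Phi|+\tau^{-2}\lesssim|\nabla\Phi|/\tau$. Each integration by parts therefore gains $R^{-\zeta}$. ∎

We call such terms *negligible*.

Let $\rho_1,\dots,\rho_{d-1}\in[R^{-1/2},1]$ be powers of $2$, and put
$$\mathcal X=\{|x_i|\le\rho_i\ (i<d),\ -2\le x_d\le-\tfrac12\},\qquad\mathcal Y=\{|y_i|\le\rho_i\ (i<d),\ |y_d|\le\tfrac18\}.$$

**Proposition 8.** *For large $q$ there is $\kappa_0\in(0,\zeta]$ with the following property. Let $2\le J\le R^{\kappa_0}$ and $1/J\le\beta\le1$. Let $\mu$ be $(s,C)$-Frostman on $\mathcal X$, let $\nu$ be a probability measure on $\mathcal Y$, and let $G$ be a Borel set of pairs. Assume:*

- **(H1)** *$\nu(T\cap G_x)\le Jr^s$ for every $x\in\mathcal X$ and every $r$-tube $T$ through $x$.*
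- **(H2)** *For every $x\in\mathcal X$ and every nonempty $U\subset\{i:\rho_i\ge KR^{-1/2}\}$, the image of $\nu$ under $y\mapsto(\omega_i(x,y)/\rho_i)_{i\in U}$ gives mass at most $\beta$ to the $1/J$-neighbourhood of every hyperplane.*

*Then there is a Borel function $\chi:\mathcal X\times2\mathcal Y\to[0,1]$ with $|\partial_y^\alpha\chi|\lesssim_\alpha R^{|\alpha|/2}$ such that*
$$(\mu\times\nu)\{\chi\ne1\}\lesssim(\log R)^{M+1}\big((\mu\times\nu)(G^c)+\beta^{1/d}|\mu|\big)+R^{-2d},\tag{8}$$
$$\int_{\mathcal Y}\Big|\int F_x(y)\chi(x,y)\,d\mu(x)\Big|^2dy\le R^{\,s-d+O(q^{-1}\log q)}|\mu|.\tag{9}$$

*Proof.* Note that $|\omega_i|\lesssim\rho_i$ on $\mathcal X\times2\mathcal Y$.

Suppose first that fewer than $k_d$ of the $\rho_i$ exceed $r=K^{-q}$. Then $O(r^{1-k_d})$ $r$-tubes through $x$ cover $\mathcal Y$, and (H1) gives $\nu(G_x)\le1/2$ for all $x$. In this case $\chi=0$ works. So assume that at least $k_d$ of the $\rho_i$ exceed $K^{-q}$.

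**Step 1: cells and classes.** For $0\le n\le M$ put $\delta_n=K^{-n}$, $\ell_n=R\delta_n=R^{T_n}$, and
$$b_i(n)=\max\Big(\delta_n\rho_i,\frac1{R\rho_i}\Big),\qquad U_n=\{i:\rho_i>\ell_n^{-1/2}\},\qquad\Xi_n=\prod_{i<d}\min(\rho_i,\ell_n^{-1/2}).$$
Thus $b_i(n)=\delta_n\rho_i$ for $i\in U_n$, and $b_i(n)=1/(R\rho_i)$ otherwise. An *$n$-cell* is a dyadic box with sides $b_1(n),\dots,b_{d-1}(n),\delta_n$. These grids are nested. An *$n$-slab* is a set $\{x_d\in I\}$, where $I$ is a dyadic interval of length $\delta_n$.

Set $\chi=0$ at points lying in some cell of mass less than $R^{-3d}$. These have total mass $\lesssim R^{-2d}$. Divide the other points into $\lesssim(\log R)^{M+1}$ classes, according to the powers of two $m_0,\dots,m_M$ for which the $n$-cell of the point has mass in $(m_n/2,m_n]$. It suffices to treat one class $X$. From now on we consider only cells meeting $X$.

Define $h_n$ and $S_n=h_n-\frac{d-1}2T_n$ by
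$$R^{S_n}=K^{-1}R^sm_n\Xi_n.$$
An $n$-cell is covered by $\prod_i\max(1,(\ell_n\rho_i)^{-1})$ cubes of side $\delta_n$. Hence $R^sm_n\Xi_n\lesssim\ell_n^{s-(d-1)/2}$, and so $h_n\le sT_n$. Since $\Xi_n\ell_n^{(d-1)/2}$ is nonincreasing in $n$,
$$1\le m_n/m_{n'}\le R^{h_n-h_{n'}}\qquad(n\le n').\tag{10}$$
Thus $(h_n)$ is as in Lemma 6. Let $\mathcal Z$ consist of the levels $n<q$, the levels $n>M-10q$, and the levels with $\ell_n^{-1/2}<\rho_i<K^{2q}\ell_n^{-1/2}$ for some $i$.

**Step 2: the numbers $L_n$.** A *cutoff of level $v$* is a function $X\times2\mathcal Y\to[0,1]$ that depends on $x$ only through its $v$-cell and whose $y$-derivatives of order $\alpha$ are $\lesssim_\alpha\ell_v^{|\alpha|/2}$.

Steps 4 and 5 construct at most $M(q+1)$ cutoffs of positive level. Their construction does not involve the numbers $L_n$ below. Let $\chi_n$ be the product of those of level greater than $n$, and put $\chi=\chi_0$.

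Let $\phi$ be a standard bump function equal to $1$ on $\mathcal Y$ and supported in $2\mathcal Y$. Norms and inner products are taken in $L^2(\phi\,dy)$. For an $n$-cell $P$ put
$$W_P(y)=\int_{P\cap X}F_x(y)\chi_n(x,y)\,d\mu(x).$$
Let $L_n\ge0$ be least such that $\|W_P\|^2\le R^{L_n-s}\mu(P)$ for all $n$-cells $P$.

If $P'\subset P$ is an $n'$-cell, write $\widetilde W_{P'}$ for the part of $W_P$ coming from $P'$. Cutoffs of level at most $n'$ do not depend on $x\in P'$, so
$$|\widetilde W_{P'}|\le|W_{P'}|.\tag{11}$$

We verify the hypotheses of Lemma 6. This gives (9), since $2\varepsilon-s=s-d$.

**Step 3: the bound for $L_M$, and (A), (B).** The map $y\mapsto(\omega(x,y),|x-y|^2)$ has Jacobian $\sim1$. Hence, for measurable $\Omega\subset\mathbb R^{d-1}$,
$$\int_{\{\omega(x,y)\in\Omega\}}|F_x|^2\phi\,dy\lesssim|\Omega|.\tag{12}$$
In particular $\|F_x\|^2\lesssim\Xi_M$. Since $S_M\le0$, this gives $L_M=O(1/M)$.

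Let $P$ be an $n$-cell. Split $W_P=\sum_IW_{P,I}$ over the $K$ slabs $I$ of level $n+1$ that meet $P$.

Suppose that $x,x'$ lie in one slab, in $(n+1)$-cells that are more than $R^\zeta$ cells apart in coordinate $i$. By (7), $|\omega_i(x,y)-\omega_i(x',y)|\gtrsim R^\zeta b_i(n+1)$. Put $\tau=\min(\rho_i,\ell_{n+1}^{-1/2})$. Then $b_i(n+1)\ge(R\tau)^{-1}$, so this pair is negligible by Lemma 7 with $U=\{i\}$. Using (11), we get
$$\sum_I\|W_{P,I}\|^2\lesssim R^{d\zeta}R^{L_{n+1}-s}\mu(P).\tag{13}$$
Cauchy–Schwarz now gives (A). Also, (13) bounds the contribution of equal or adjacent slabs to $\|W_P\|^2$.

Now let $x,x'\in P$ lie in distinct non-adjacent slabs, and put $U=U_n$. (If $U$ is empty, $\mathbb R^U$ is a point.) By (7),
$$|\omega_U(x,y)-\omega_U(x',y)|\sim|x_d-x_d'|\,|\omega_U(x,y)-\omega_U(x,x')|,\qquad\delta_{n+1}\le|x_d-x_d'|\le\delta_n.\tag{14}$$
Insert a smooth cutoff to the region $|\omega_U(x,y)-\omega_U(x,x')|\lesssim K^2\ell_n^{-1/2}$. The complementary part is negligible by Lemma 7 with $\tau=\ell_n^{-1/2}$. In the region itself, each of $\omega(x,y)$ and $\omega(x',y)$ lies in a set of measure $\lesssim K^{2d}\Xi_n$. By (12) and Cauchy–Schwarz, non-adjacent slabs contribute
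$$\lesssim K^{2d}\,\Xi_n\,\mu(P)^2\le K^{2d+1}R^{S_n-s}\mu(P).$$
This proves (B).

**Step 4: proof of (C).** Suppose that $n$ is not dense. By (10), there is $n'\in(n,n^*]$ such that, with $\delta=K^{n-n'}$,
$$m_n/m_{n'}\le K^{-3d}\delta^{-s}.$$
Since $n'\le n^*$, we have $\delta\ge\ell_{n'}^{-1/2}\ge\ell_n^{-1/2}$. Put $U=U_n$.

Let $P'$ be an $n'$-cell inside an $n$-cell $P$. Let $\Sigma$ be the set of slopes $\omega_U(x,x')$, where $x\in P'\cap X$ and $x'\in P\cap X$ lie in distinct non-adjacent $(n+1)$-slabs. These slopes are $O(K)$, and $b_i(n')\le\delta_{n'}$ for $i\in U$. So the slope varies by $O(K^2\delta)$ when $x$ and $x'$ move within their $n'$-cells. Hence $\Sigma$ is covered by $2m_n/m_{n'}$ balls of radius $O(K^2\delta)$.

Choose $\psi:\mathbb R^U\to[0,1]$, smooth at scale $K^2\delta$, equal to $0$ within $K^2\delta$ of $\Sigma$ and to $1$ at distance more than $2K^2\delta$ from $\Sigma$. Fix $x_{P'}\in P'\cap X$, and use the cutoff $\psi(\omega_U(x_{P'},y))$ for $x\in P'$. It is a cutoff of level $n'$.

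For $x\in P'$ we have $\omega_U(x,y)=\omega_U(x_{P'},y)+O(\delta)$. By (14) and Lemma 7 with $\tau=\ell_n^{-1/2}$, all non-adjacent slabs now have negligible interaction. So (13) gives (C).

For $i\notin U$ we have $|\omega_i|\lesssim\rho_i\le\delta$. Thus the cutoff differs from $1$ only on $2m_n/m_{n'}$ tubes through $x$ of width $O(K^2\delta)$. By (H1), their part in $G_x$ has $\nu$-measure $\lesssim JK^{2s-3d}\le\beta$. This is acceptable in (8).

**Step 5: proof of (D).** Let $n\notin\mathcal Z$ be dense and let $n<n'\le n+q$. Put $\delta=K^{n-n'}$, $U=U_n$ and $u=\#U$. By the definition of $\mathcal Z$ and our initial assumption:

- $u\ge k_d\ge(d+1)/2$, and $U_v=U$ for $n\le v\le n'$;
- $\delta_n\le\delta$;
- $\delta\rho_i\ge\ell_{n'}^{-1/2}$ for $i\in U$, and $\rho_i\le\delta$ for $i\notin U$.

Fix an $n$-cell $P$. Rescale its coordinates $x_U,x_d$ to $[0,1]^{u+1}$ and ignore the others, which are not subdivided. The $v$-cells in $P$ become cubes of side $K^{n-v}$. Let $\mathcal P$ be the set of centres $z_{P'}$ of the $n'$-cells $P'\subset P$.

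Choose $x_P\in P\cap\mathcal X$ at which $\nu(G_x^c)$ is at most its $\mu$-average over $P$. Put
$$\theta(y)=\big(\omega_i(x_P,y)/\rho_i\big)_{i\in U},$$
and let $\Theta$ be the image of $\nu|_{G_{x_P}}$ under $\theta$. For $r\ge\delta$, the preimage of an $r$-ball lies in an $O(r)$-tube through $x_P$. So (H1) gives $\Theta(B(\theta,r))\lesssim Jr^s$ for such $r$. The hyperplane bound for $\Theta$ follows from (H2).

Density of $n$ gives, for $n\le v\le n'$,
$$\frac{m_v}{m_n}=R^{S_v-S_n}K^{(n-v)u/2}\le K^{3d}K^{(n-v)(u+1)/2}.$$
Put $\Gamma=R^{S_n-S_{n'}}=\delta^{u/2}m_n/m_{n'}$, so that $\Gamma\ge K^{-3d}$. Let $j$ be $j_1=\lfloor u/2\rfloor+1$ or $j_2=\lceil u/2\rceil+1$. Then $j\le u$ and $t=u+1-j\le(u+1)/2<s$. A $v$-cell contains at most $2m_v/m_{n'}$ points of $\mathcal P$. So $\mathcal P$ satisfies the hypothesis of Proposition 5 with
$$A_j=K^{O(1)}\,\Gamma\,\delta^{u/2+1-j}.$$
Since $j_1+j_2=u+2$, we have $A_{j_1}A_{j_2}=K^{O(1)}\Gamma^2$. Hence one of the two choices satisfies
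$$A_j^{1/j}\le K^{O(1)}\Gamma^{2/(u+2)}\le K^{O(1)}\Gamma^c.$$
Apply Proposition 5 with this $j$, with $CJ$ in place of $J$, and with $D=2K$. Note that $\delta^{-1/q}\le K$, and choose $\kappa_0$ so that $(CJ)^N\le K$. Then $H\le K^{O(1)}\Gamma^c$.

Call two $n'$-cells $P',P''\subset P$ *$\theta$-aligned* if $|\pi_\theta(z_{P'}-z_{P''})|\le K\delta$. Consider the set of $\theta$ for which $P'$ is $\theta$-aligned with more than $H$ cells. Choose $\psi_{P'}:\mathbb R^U\to[0,1]$, smooth at scale $\delta$, equal to $0$ on this set and to $1$ outside its $\delta$-neighbourhood. Use the cutoff $\psi_{P'}(\theta(y))$ for $x\in P'$. It has level $n'$, because $\delta\rho_i\ge\ell_{n'}^{-1/2}$.

By (2) and the choice of $x_P$, the pairs with $x\in P$ at which this cutoff differs from $1$ have measure
$$\lesssim\beta^{1/d}\mu(P)+\int_P\nu(G_x^c)\,d\mu(x).$$
This is acceptable in (8).

Finally, let $x\in P'$ and $x'\in P''$. For $i\in U$, (7) gives $\omega_i(x,y)/\rho_i=\theta_i(y)+O(\delta_n)$. Therefore
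$$\frac{(x_i-x_i')-\omega_i(x,y)(x_d-x_d')}{\delta_n\rho_i}=\big(\pi_{\theta(y)}(z_{P'}-z_{P''})\big)_i+O(\delta).$$
Where $|\pi_{\theta(y)}(z_{P'}-z_{P''})|\ge K\delta/2$, it follows from (7) that
$$|\omega_U(x,y)-\omega_U(x',y)|\gtrsim K\delta_n\,\delta\min_{i\in U}\rho_i\ge K\ell_n^{1/2}/R.$$
After a smooth partition, this region is negligible by Lemma 7 with $\tau=\ell_n^{-1/2}$. Thus, up to negligible terms,
$$\|W_P\|^2\le\int\sum_{P',P''\ \theta(y)\text{-aligned}}|\widetilde W_{P'}(y)|\,|\widetilde W_{P''}(y)|\,\phi(y)\,dy\le H\sum_{P'}\|\widetilde W_{P'}\|^2.$$
The last step uses that $P'$ is aligned with at most $H$ cells wherever $\widetilde W_{P'}(y)\ne0$. With (11), this proves (D) and completes the proof. ∎

## 6. Proof of Theorem 1

It suffices to find one pin. Indeed, $x\mapsto|\Delta_x(E)|$ is upper semicontinuous, so the bad pins in $E$ form a Borel set. If that set had dimension greater than $s$, we could apply the first assertion to a compact subset of it and get a contradiction.

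Assume $E\subset B(0,1)$. Fix $s<\bar s<\min(k_d,\dim_HE)$ and a $(\bar s,C)$-Frostman probability measure $\lambda$ on $E$.

If $\lambda$ charges a hyperplane $V$, then $\dim_H(E\cap V)>d/2$. The Peres–Schlag theorem in $V\cong\mathbb R^{d-1}$ then gives a pin. So assume that $\lambda$ charges no hyperplane. By compactness, $\sup_V\lambda(V^r)\to0$ as $r\to0$, where from now on $V$ ranges over $k_d$-planes.

### Removing heavy plates

**Lemma 9.** *There are $\eta,N_0>0$, dyadic numbers $r_i=r_0^{2^i}\to0$, a decreasing sequence of sets of pairs $\Omega_i$, and Borel sets of pairs $G_i$, with the following properties.*

1. *Each $\Omega_i$ is a union of products of dyadic $r_i$-cubes, and $\Omega_\infty=\bigcap_i\Omega_i$ has positive $\lambda^2$-measure.*
2. *$\lambda^2(\Omega_i\setminus G_i)\le2r_i^\eta$.*
3. *$\lambda(T\cap(G_i)_x)\le r_i^{-N_0}r^s$ for every $x$ and every $r$-tube $T$ through $x$.*

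*Proof.* Take $r_0$ so small that $\lambda(V^{r_0})<1/100$ for all $V$. Define $\eta$ by $r_0^\eta=1/100$, so that $\eta\to0$ as $r_0\to0$. Let $A_i$ be the union of the products of two $r_i$-cubes that meet a common $V^{r_i}$ with $\lambda(V^{r_i})\ge r_i^\eta$. Then $A_0=\emptyset$.

Apply Lemma 2 with $r=r_i$ and $J=r_i^{-1/(2N)}$. If $r_0$ is small, then $rJ^{-N}=r_i^{3/2}\ge2d\,r_{i+1}$ and $1/J\le r_{i+1}^\eta$. So for $x$ outside a set of measure $r_{i+1}^\eta$, we have $(A_{i+1})_x\cap B(0,1)\subset V_x^{r_i}$. This plate either has measure less than $r_i^\eta$ or lies in $(A_i)_x$. Hence $\lambda^2(A_{i+1}\setminus A_i)\le2r_i^\eta$, and these bounds sum to less than $1$.

Put $\Omega_i=(A_0\cup\dots\cup A_i)^c$. Apply Proposition 3 with $t=\bar s$, $t'=s$ and $J=1/r_i$. Let $G_i$ be the set of $(x,y)\notin B$ with $y\notin V_x^{r_i}$. The same dichotomy gives property 2. ∎

Choose balls $X_0,Y_0$, with radii $1/100$ of the distance between their centres, such that $\lambda^2(\Omega_\infty\cap(X_0\times Y_0))>0$. After a similarity, which changes only constants, the centres are at distance $1$. Put $\mu=\lambda|_{X_0}$ and $\nu=\lambda|_{Y_0}$.

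Fix $q$ so that $q^{-1}\log q$ is sufficiently small in terms of $d$ and $\bar s-s$. Then put
$$\kappa=\frac{\kappa_0}{2N_0+5d},\qquad J=R^{\kappa_0},\qquad\beta=J^{-\kappa/2}.$$
For large $R=K^M$, let $i=i(R)$ be the first index with $r_i\le R^{-\kappa}$. Then $r_i\ge R^{-2\kappa}$. Let $\sigma_x^R$ be the image of $\nu|_{(\Omega_i)_x}$ under $y\mapsto|x-y|^2$.

Let $\varphi$ be a real, even Schwartz function such that $\widehat\varphi=1$ on $[-1,1]$ and $\widehat\varphi$ is supported in $[-2,2]$. Put $\varphi_R=R\varphi(R\,\cdot)$, $R_-=2^{-M}R$ and $\Psi_R=\varphi_R-\varphi_{R_-}$. We claim that, for some $\eta'>0$,
$$\int\|\Psi_R*\sigma_x^R\|_{L^1[-4,4]}\,d\mu(x)\lesssim R^{-\eta'}.\tag{15}$$

### The claim implies the theorem

We have
$$\varphi_R*\sigma_x^R-\varphi_{R_-}*\sigma_x^{R_-}=\Psi_R*\sigma_x^R+\varphi_{R_-}*(\sigma_x^R-\sigma_x^{R_-}).$$
By (15), the first terms are summable in $L^1[-4,4]$ for $\mu$-almost every $x$. The second terms are summable because the measures $\sigma_x^R$ decrease. Their limit $\sigma_x^\infty$ is the image of $\nu|_{(\Omega_\infty)_x}$.

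So $\varphi_R*\sigma_x^R$ converges in $L^1[-4,4]$, and it converges weakly to $\sigma_x^\infty$. Hence $\sigma_x^\infty$ is absolutely continuous for almost every $x$. It is nonzero for a set of $x\in E$ of positive measure, and for these $|\Delta_x(E)|>0$.

### Proof of (15)

Put $w_x=\Psi_R*\big(\mathbf 1_{[-4,4]}\operatorname{sgn}(\Psi_R*\sigma_x^R)\big)$. This family is as in Section 5, and moreover $|w_x|\lesssim1$ and $|w_x'|\lesssim R$. The left side of (15) equals
$$\sum_Q\int_Q\int F_x(y)\,d\mu_Q(x)\,d\nu(y).$$
Here $Q$ ranges over the $r_i$-cubes, and $\mu_Q$ is the restriction of $\mu$ to $\{x:\{x\}\times Q\subset\Omega_i\}$.

**Convex pieces.** Write $\mathcal C^+=\mathcal C+B(0,R^{\zeta-1/2})$. Start with $\nu'=\nu|_Q$. Choose a compact convex $\mathcal C\subset\overline Q$ for which $\nu'(\mathcal C)/|\mathcal C^+|^\kappa$ is at least half its supremum. Remove the piece $\nu'|_{\mathcal C}$ from $\nu'$, and repeat until $|\nu'|\le R^{-3d\kappa}$.

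The mass left over in all the cubes is $\lesssim R^{-d\kappa}$, which is acceptable. Comparison with $\overline Q$ shows that every piece has mass at least $R^{-4d\kappa}$.

Fix a piece, and let $\nu_*$ be its normalization to a probability measure. By Lemma 9 it satisfies (H1) with $G=G_i$. By the choice of $\mathcal C$,
$$\nu_*(\mathcal C')\le2\big(|\mathcal C'^+|/|\mathcal C^+|\big)^\kappa\qquad\text{for all compact convex }\mathcal C'\subset\mathcal C.\tag{16}$$
By John's theorem, after a translation there is an ellipsoid $\mathcal E$ centred at $0$ with $\mathcal E/d\subset\overline{\mathcal C^+}\subset\mathcal E$. It contains $B(0,R^{\zeta-1/2})$ and has diameter $\lesssim R^{-\kappa}$.

**Boxes.** Greedily choose $x_1,x_2,\ldots\in X_0$, each outside the earlier cylinders $\mathbb Rx_l+\mathcal E$, until these cylinders cover $X_0$. There are $\lesssim R^{d/2}$ of them. Split $\mu_Q=\sum_l\mu_l$, with $\mu_l$ carried by the $l$-th cylinder.

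For fixed $l$, choose orthonormal coordinates in which $x_l$ lies on the negative $x_d$-axis and the projection of $2\mathcal E$ to $\{x_d=0\}$ has its axes along the coordinate axes. Let $\rho_1,\dots,\rho_{d-1}$ be its semi-axes, rounded up to powers of $2$. Then $\mu_l$ is carried by $\mathcal X$, and $2\mathcal E\subset\mathcal Y$.

We check (H2). The preimage of the $1/J$-neighbourhood of a hyperplane is either empty or contained in a slab $\{|\Lambda|\lesssim1/J\}$, where
$$\Lambda(y)=\sum_{p\in U}\frac{n_p(y_p-x_p)}{\rho_p}-c_0(y_d-x_d),\qquad|n|=1,\quad|c_0|\lesssim1.$$
The sum oscillates by $\gtrsim1$ on $\mathcal E/d$, while the last term oscillates by $\lesssim R^{-\kappa}$. So $\Lambda$ oscillates by $\gtrsim1$ on $\mathcal C^+$. Also $|\nabla\Lambda|R^{\zeta-1/2}\lesssim R^\zeta/K\le1/J$. If $\mathcal C'$ is the intersection of $\mathcal C$ with the slab, it follows that $|\mathcal C'^+|\lesssim|\mathcal C^+|/J$. Now (16) gives $\nu_*(\mathcal C')\lesssim J^{-\kappa}$, so (H2) holds for large $R$.

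Proposition 8 therefore supplies cutoffs $\chi^{(l)}$. Put
$$W_l(y)=\int F_x(y)\chi^{(l)}(x,y)\,d\mu_l(x),\qquad W=\sum_lW_l.$$

**Orthogonality of the boxes.** Use as weight a bump function equal to $1$ on $\mathcal E$ and supported in $2\mathcal E$. Apply Lemma 7 with $\tau=R^{-1/2}$ and $U=\{1,\dots,d-1\}$. It shows that $\langle W_l,W_{l'}\rangle$ is negligible unless
$$|\omega(x,y)-\omega(x',y)|\le R^{\zeta-1/2}$$
for some $y\in2\mathcal E$ and some $x,x'\in X_0$ in the two cylinders. In that case $t_{l'}x_{l'}=x_l+z_{l'}$, with $t_{l'}\in[\frac12,2]$ and $z_{l'}\in O(1)\mathcal E$.

If two such vectors $z_{l'},z_{l''}$ differed by an element of $\mathcal E/2$, then each of $x_{l'},x_{l''}$ would lie in the cylinder of the other. The greedy choice excludes this. By volume, each $l$ thus interacts with $O(1)$ indices $l'$. Hence (9) gives
$$\int_{\mathcal E}|W|^2\lesssim R^{\,s-d+O(q^{-1}\log q)}.$$

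**Conclusion.** Let $f$ be the convolution of $\nu_*$ with the normalized indicator of $B(0,R^{-1-\zeta})$. It is supported in $\mathcal E$, and
$$\|f\|_2^2\le\|f\|_\infty\lesssim R^{4d\kappa+(1+\zeta)(d-\bar s)}.$$
Since $|\nabla W|\lesssim R$ and $4d\kappa\le\zeta$, our choice of $q$ gives
$$\Big|\int W\,d\nu_*\Big|\lesssim R^{-\zeta}+\|W\|_{L^2(\mathcal E)}\|f\|_2\lesssim R^{-\zeta}+R^{(s-\bar s)/2+O(q^{-1}\log q)}\lesssim R^{-\zeta}.$$
By (8) and $|F_x|\lesssim1$, removing the cutoffs changes this integral by
$$\lesssim(\log R)^{M+1}\big((\mu_Q\times\nu_*)(G_i^c)+\beta^{1/d}\big)+R^{-d}.$$
Multiply by the mass of the piece, and sum over all pieces and cubes. The masses sum to at most $1$. The weighted sum of the quantities $(\mu_Q\times\nu_*)(G_i^c)$ is at most $\lambda^2(\Omega_i\setminus G_i)\le2R^{-\eta\kappa}$. Every resulting term is bounded by a fixed negative power of $R$. This proves (15), and with it Theorem 1. ∎
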